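# A Recursive Sketching Method for the Bellman Equation: From Distributed Averaging to Almost Horizon-Free Policy Evaluation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Agents that each hold part of the data about a Markov reward process can multiply a vector by its transition matrix with one call to distributed averaging. We ask how many such products, or *backups*, are needed to compute the value function. Value iteration uses about $H=1/(1-\gamma)$, and this is known to be optimal among methods whose iterates stay in the span of earlier answers. We show that $2^{O(\sqrt{\log H})}$ backups, times logarithmic factors, suffice for every transition matrix. The method tolerates inexact backups, never uses the transpose, and needs almost linear additional computation. As a consequence, agents with arbitrary heterogeneous data can attain the centralized minimax error in $\sqrt{\kappa(L)}\,H^{o(1)}$ rounds, up to logarithmic factors, while sending one vector per round. Here $\kappa(L)$ is the condition number of the network. For policy optimization we obtain $\widetilde O(H^{2/3})$ backups, which is below the communication barrier for federated Q-learning.

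## 1 Introduction

Suppose that we want the value function $J^*=(I-\gamma P)^{-1}r$ of a Markov reward process on the states $\{1,\dots,n\}$. The rewards $r\in[0,1]^n$ and the discount factor $\gamma\in[0,1)$ are known. The stochastic matrix $P$ is available only through a *backup oracle*, which is a fixed measurable map $\mathcal B$ satisfying

$$\|\mathcal B(f)-Pf\|\le\zeta\|f\|\qquad\text{for all } f\in\mathbb R^n. \tag{1}$$

Throughout, $\|\cdot\|$ is the $\ell_\infty$ norm and $H=1/(1-\gamma)$ is the horizon. The goal is to approximate $J^*$ within $\varepsilon$ using few calls to $\mathcal B$. Reading $P$ column by column takes $n$ calls, and value iteration takes $O(H\log(H/\varepsilon))$. In the following two examples, the number of calls governs the cost of communication.

**Decentralized multi-agent policy evaluation [1, 2].** There are $N$ agents on a connected graph with a gossip matrix $L$. This matrix is symmetric and positive semidefinite, its off-diagonal entries are supported on the edges, and its kernel consists of the constant vectors. Let $\kappa(L)$ be the ratio of its largest to its smallest nonzero eigenvalue.

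Agent $i$ holds a model $(P_i,r_i)$, which may describe its own environment or summarize its own samples. The target is the value function of the averaged model $(\bar P,\bar r)$. Since $\bar Pf$ is the average of the vectors $P_if$, a backup costs $\widetilde O(\sqrt{\kappa(L)})$ rounds of accelerated gossip [3].

Zhang, Pananjady and Romberg [1] obtain accelerated policy evaluation when all agents see the same transition samples. Only the rewards need to be averaged in that case, but the transition error does not decrease with $N$. With private transitions, the direct approaches either send matrices or multiply the number of rounds by $H$.

**Federated policy optimization [4, 5].** Now each state has a set of actions, with $m\ge n$ state-action pairs in all. The matrix $P$ is $m\times n$ and $r\in[0,1]^m$. The target solves $J^*=\operatorname{Max}(r+\gamma PJ^*)$, where $\operatorname{Max}$ maximizes over the actions at each state. If the agents have a server, a backup is one round of communication.

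### 1.1 Related work

Many attempts have been made to accelerate value iteration. Goyal and Grand-Clément [6] obtain a $\sqrt H$ dependence for reversible chains. They also show that $\Omega(H)$ iterations are needed in general if each iterate lies in the span of earlier iterates and their Bellman updates. Lee and Ryu [7] and Li, Lan and Pananjady [8] prove related lower bounds, again under span conditions. We know of no earlier bound in the model (1) that is sublinear in $H$ and polylogarithmic in $n$ for general $P$.

In federated learning, Salgia and Chi [4] attain the optimal sample complexity with $\widetilde O(H)$ rounds. They prove that Q-learning with local steps and intermittent averaging needs $\widetilde\Omega(H)$ rounds to benefit from collaboration. For evaluation, averaging once suffices when the environments are identical and each agent has enough data [9]. With heterogeneous environments this is biased, and methods that correct the bias, such as [10], use a number of rounds polynomial in $H$.

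When the entries of $P$ are given, directed Laplacian solvers run in nearly linear time [11, 12]. They rely on stationary distributions and degree-preserving sparsifiers, which (1) does not supply. For symmetric Laplacians, Jambulapati et al. [13] recover a preconditioner from polylogarithmically many matrix-vector products.

Our method builds on several known ideas.

- Correcting an approximate model with accurate backups underlies variance-reduced value iteration [14] and operator splitting [15].
- Recursive preconditioning is familiar from multigrid, and it produces a similar subpolynomial factor in [11].
- Sampling from linear measurements comes from the streaming literature [16, 17]. Our sampler is a Poisson variant of the duplication idea of Jayaram and Woodruff [17].
- Random rounding as a means of reusing randomness is due to Saks and Zhou [18].
- Jin, Karmarkar, Sidford and Wang [19] reuse samples across subproblems of shorter horizon. Our result for policy optimization combines their trade-off with the sampler.

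The new step is to sample the *long-range* transition matrices of the chain by running the solver itself on random vectors.

### 1.2 Contributions

We prove that, up to logarithmic factors:

- policy evaluation needs only $2^{O(\sqrt{\log H})}$ backups, with no assumption on the chain (Theorem 1);
- policy optimization needs only $H^{2/3}$ backups (Theorem 2);
- decentralized policy evaluation attains the minimax error of the pooled data in $\sqrt{\kappa(L)}\,H^{o(1)}$ rounds, for every number of agents and every sample size (Corollary 1);
- communication linear in $H$ is not necessary for federated policy optimization (Corollary 2).

## 2 Recursive Sketching Method

An empirical transition matrix with $K$ samples per row is accurate to about $K^{-1/2}$ on any one fixed vector. It can therefore precondition a Bellman equation whose horizon is much smaller than $\sqrt K$. We apply this observation at every time scale.

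**A ladder of transition matrices.** Assume $H\ge16$, and set

$$d=\lfloor\sqrt{\log_2H}\rfloor,\qquad k=H^{1/d}\ge4,\qquad\beta=1-1/k.$$

For $0\le j\le d$, define

$$\gamma_j=1-k^{-j},\qquad Q_j=k^{-j}P(I-\gamma_jP)^{-1}.$$

The matrix $Q_j$ is stochastic: it runs the chain for a geometric number of steps with mean $k^j$. We have $Q_0=P$, $\gamma_d=\gamma$, and

$$kQ_j(I-\beta Q_{j-1})=Q_{j-1},\qquad(I-\gamma_jP)^{-1}=I+(k^j-1)Q_j. \tag{2}$$

The second identity is immediate. For the first, put $A_j=P+k^j(I-P)$. Then $Q_j=PA_j^{-1}$ and $k(I-\beta Q_{j-1})=A_jA_{j-1}^{-1}$.

**Samples from backups.** We next describe random vectors, called *probes*, whose inner products with an unknown distribution $q$ yield a sample from $q$. Fix $\alpha\in(0,1/2]$ and set

$$\ell=1+\log n,\qquad U=\lceil600\ell\log(8/\alpha)\rceil,\qquad W=\lceil16\log(8U/\alpha)\rceil.$$

Give each state $y$ a distinct code $b(y)\in\{\pm1\}^{\lceil\log_2n\rceil}$.

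A *sketch* consists of $U$ independent trials and an independent uniform shift $\theta\in[0,1)$. In a trial, each state independently receives a Poisson$(1)$ number of points. Point $i$, located at state $y_i$, receives an independent weight $\omega_i$ with $\Pr(\omega_i>t)=1/t$ for $t\ge1$. It also receives independent uniform signs $\xi_{i1},\dots,\xi_{iW}$. The probes of the trial are

$$f_0(y)=\sum_{i:y_i=y}\omega_i,\qquad f_l(y)=\sum_{i:y_i=y}\xi_{il}\omega_i,\qquad f'_l(y)=b_l(y)f_0(y).$$

A sketch thus has $F=O(\log^3(n/\alpha))$ probes.

The decoder sees the rounded numbers $[q\cdot f]:=\lfloor q\cdot f+\theta\rfloor$. It *accepts* a trial if

$$[q\cdot f_0]\ge30\quad\text{and}\quad|[q\cdot f_l]|\ge0.9\,[q\cdot f_0]\quad\text{for }1\le l\le W. \tag{3}$$

From the first accepted trial, it outputs the state whose code matches the signs of the numbers $[q\cdot f'_l]$. If there is no such trial or state, it outputs state $1$.

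For a stochastic matrix $Q$, the products $Qf$ allow all rows to be decoded at once. A *model* of $Q$ is built from $K$ independent sketches: its row $s$ is the empirical distribution of the $K$ states decoded for row $s$. We call the model *ideal* if the products $Qf$ are exact.

**The algorithm.** For a sufficiently large universal constant $c$, put

$$\Lambda=\log\frac{3mH}{\varepsilon\delta},\quad\alpha=\frac1{4k^3},\quad R=\lceil c\Lambda\rceil,\quad K=\Big\lceil\frac{c\Lambda}{\alpha^2}\Big\rceil,\quad M=2^{4d+1}R.$$

Here $\delta$ is the failure probability, and $m=n$ for policy evaluation.

> **Algorithm 1: Recursive sketching**
>
> For $j=0,\dots,d-1$, build $M$ models of $Q_j$ from fresh sketches. For each probe $f$, use $k^{-j}\mathcal B(\mathrm{Solve}(j,f))$ in place of $Qf$, where $Q=Q_j$. Finally, output $\mathrm{Solve}(d,r)$.
>
> **Solve**$(j,f)$, which approximates $(I-\gamma_jP)^{-1}f$:
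> 1. Mark all stored models as unused, and set $x=0$.
> 2. Repeat $R$ times: set $\rho=f-x+\gamma_j\mathcal B(x)$, and then $x\leftarrow x+\rho+(k^j-1)\,\mathrm{Apply}(j,j+1,\rho)$.
> 3. Return $x$.
>
> **Apply**$(j,p,f)$, which approximates $Q_jf$ within $k^{-p}\|f\|$:
> 1. If $j=0$, return $\mathcal B(f)$. Otherwise, if $p=0$, return $0$.
> 2. Take the next unused model $\widehat Q$ of $Q_{j-1}$ and mark it as used. Set $w=k^{-1}\sum_{0\le t<t_0}(\beta\widehat Q)^tf$, where $t_0=\lceil k\log(1/\alpha)\rceil$.
> 3. Set $y=\mathrm{Apply}(j-1,p+2,w)$.
> 4. Set $g=f-kw+(k-1)y$.
> 5. Return $y+\mathrm{Apply}(j,p-1,g)$.

Moving up one level multiplies the horizon by $k$, but it multiplies the number of backups in Solve only by a constant. Building the models costs a factor polynomial in $k$. That factor does not compound across levels, because the same models serve every later call.

## 3 Main Results

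In all statements, $\varepsilon,\delta\in(0,1)$ and $C$ is a sufficiently large universal constant.

**Theorem 1.** *Let $P$ be any $n\times n$ stochastic matrix, and suppose that (1) holds with $\zeta\le e^{-C\Lambda}$. There is a randomized algorithm that uses at most*

$$C\,2^{15\sqrt{\log_2H}}\,\Lambda^6$$

*backups and returns $\widehat J$ with $\|\widehat J-J^*\|\le\varepsilon$ with probability at least $1-\delta$. Its expected number of additional arithmetic operations is at most $n\,2^{O(\sqrt{\log H})}\,O(\Lambda^7)$.*

**Remark 1.** For every fixed $a>0$, the bound is $O_a(H^a\Lambda^6)$. Its dependence on $H$ is therefore smaller even than the $\sqrt H$ that momentum gives for reversible chains. The lower bounds of [6–8] do not apply, because the probes lie outside the span of previous answers. Theorem 1 shows that, for the tabular problem (1), such span conditions cannot be removed.

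**Remark 2.** The tolerance $\zeta$ is inverse polynomial, so the method does not hide information in long digit expansions. It does depend on the rows of $P$ being probability distributions. For general positive definite systems, every randomized algorithm needs a number of products polynomial in the condition number [20].

**Remark 3.** For explicit $P$ and polynomially bounded $H$, Theorem 1 gives an almost linear time solver that uses no spectral graph theory. It is slower than [12], but it also applies to dense or implicit matrices that admit fast multiplication.

**Theorem 2.** *For any discounted Markov decision process, suppose that (1) holds with $\zeta\le e^{-C\Lambda}$. With probability at least $1-\delta$, a total of $CH^{2/3}\Lambda^5$ backups suffices to compute the optimal value within $\varepsilon$, together with an $\varepsilon$-optimal policy.*

We now return to the two examples. The agents know $N$ and the extreme nonzero eigenvalues of $L$, and they share a random seed.

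In the *sampling model*, agent $i$ observes $T$ next states from every row of $P_i$. For every row it also observes $T$ rewards in $[0,1]$, with mean given by $r_i$. Observations are independent across agents and time, and each agent uses its empirical model as input.

**Guarantees for decentralized multi-agent policy evaluation.**

**Corollary 1.** *Let the models $(P_i,r_i)$ be arbitrary, with rewards in $[0,1]$, and let $J^*$ be the value function of their average. There is a protocol with*

$$O\Big(\sqrt{\kappa(L)}\;2^{15\sqrt{\log_2H}}\,\Lambda^6(\Lambda+\log N)\Big)$$

*rounds, in each of which an agent sends $n$ numbers to its neighbors, with the following properties.*

*(a) If each agent knows its model, then with probability at least $1-\delta$ all agents output the same $\widehat J$, and $\|\widehat J-J^*\|\le\varepsilon$.*

*(b) In the sampling model, for every $N$ and $T$, with probability at least $1-2\delta$,*

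$$\|\widehat J-J^*\|\le\varepsilon+17\sqrt{\frac{H^3\log(4m/\delta)}{NT}}. \tag{4}$$

Up to logarithms, the second term in (4) is the minimax error for one learner with $NT$ samples per state [21, 22]. The corresponding term in [1, Corollary 2], where transition samples are shared, has $T$ in place of $NT$.

The number of rounds is optimal in the worst case over networks, up to $H^{o(1)}$ and logarithmic factors. On a path with its Laplacian, $\sqrt{\kappa(L)}\asymp N$. An endpoint needs $\Omega(N)$ rounds to hear from the far half of the path, whose rewards can shift $J^*$ by order $H$.

**Guarantees for federated policy optimization.**

**Corollary 2.** *For Markov decision processes, the conclusions of Corollary 1 hold for the optimal value, with messages of $m$ numbers and $O(\sqrt{\kappa(L)}\,H^{2/3}\Lambda^5(\Lambda+\log N))$ rounds. In case (a), the agents also obtain an $\varepsilon$-optimal policy. With a server, $O(H^{2/3}\Lambda^5)$ rounds suffice.*

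Thus the optimal sample complexity, with linear speedup, is attainable in $\widetilde O(H^{2/3})$ rounds, compared with $\widetilde O(H)$ in [4]. The lower bound in [4] is specific to the class of algorithms studied there.

## 4 Proofs of Main Results

The lemmas used here are stated and proved in Section 5.

### 4.1 Proof of Theorem 1

For $H<16$, value iteration suffices. Otherwise we run Algorithm 1. Once $c$ is fixed, we take $C$ large enough that

$$\zeta\le2^{-R}/(8H^4). \tag{5}$$

**Counting backups.** Both recursive calls in Apply decrease $p+3j$ by one. The recursion tree of $\mathrm{Apply}(j,j+1,\cdot)$ therefore has at most $2^{4d+1}$ leaves, and fewer internal nodes. A call to Solve uses at most $M$ models, so the supply never runs out, and it makes at most $M+R$ backups.

There are $dMKF+1$ calls to Solve. With $D=2dM^2KF$, the whole algorithm uses a model at most $D$ times and makes at most $3D$ backups. Since $\log_2k\le\sqrt{\log_2H}+2$ and $F=O(\Lambda^3)$,

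$$D=O(d\,2^{8d}k^6\Lambda^6)=O\big(2^{15\sqrt{\log_2H}}\Lambda^6\big).$$

A model has at most $K$ nonzero entries per row, so each use takes $O(nKt_0)$ operations. Generating and decoding a sketch takes $O(nF)$ expected operations. This gives the stated computational cost.

**The ideal run.** The stored models are computed from one another, so we first analyze a run in which they are independent. Keep the same sketches and the same calls to Solve, but always store the ideal models. These are mutually independent, because each depends only on $P$ and its own sketches.

Call the use of $\widehat Q$ in $\mathrm{Apply}(j,p,f)$ *accurate* if

$$\|(\widehat Q-Q_{j-1})w^*\|\le\alpha\|w^*\|,\qquad w^*=k^{-1}(I-\beta Q_{j-1})^{-1}f. \tag{6}$$

Fix one call to $\mathrm{Solve}(j,\cdot)$ in the ideal run. Its input is either $r$ or a probe for level $j$. Hence the input is independent of all the models that the call uses, since these have levels below $j$.

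Within the call, models are used in a deterministic order, each at most once. The vector $w^*$ in (6) depends only on the input and on models used earlier in that call. It is therefore independent of $\widehat Q$. By Lemma 2(a) and a union bound over all calls, every use is accurate except with probability

$$2nD\,e^{-c\Lambda/8}.$$

Put $\eta=2^{2-R}$. By Lemma 2(b), every ideal model is $\eta$-stable except with probability $6n^2D\,2^{-R/2}$.

We have $n^2D\le c^3e^{O(\Lambda)}$, with an implied constant independent of $c$. For large $c$, the two failure probabilities therefore sum to at most $\delta$.

**Comparing the two runs.** Suppose that every use in the ideal run is accurate and every ideal model is $\eta$-stable. We show by induction on $j$ that the actual algorithm stores the ideal models.

If the models below level $j$ agree, then the calls to $\mathrm{Solve}(j,\cdot)$ are identical in the two runs. By Lemma 4, each probe $f$ for level $j$ is answered within $\eta\|f\|$ of $Q_jf$. Stability now implies that the models at level $j$ agree as well.

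The final calls therefore coincide. Lemma 4 gives $\|\widehat J-J^*\|\le2^{1-R}H\le\varepsilon$. ∎

### 4.2 Proof of Theorem 2

In this proof, set $h=H^{1/3}$, $\beta=1-1/h$ and $\alpha=1/(2h)$. Keep $R=\lceil c\Lambda\rceil$ and $K=\lceil c\Lambda/\alpha^2\rceil$. Build models $\widehat P_0,\dots,\widehat P_{R-1}$ of $P$ by sending the probes to $\mathcal B$. This costs $RKF=O(H^{2/3}\Lambda^5)$ backups.

By Lemma 2(b), these models are ideal except with probability $3mnRKF\sqrt\zeta\le\delta/3$. It therefore suffices to analyze the run with ideal models.

**Outer iteration.** We use the horizon reduction of [19]. For $u\in\mathbb R^m$, let $V(u)$ solve $V=\operatorname{Max}(u+\beta PV)$. The map $V$ is $h$-Lipschitz, and $J^*=V(r+(\gamma-\beta)PJ^*)$.

Let $\tau=\varepsilon/(4H)$, and let the $\theta_t$ be independent and uniform on $[0,1)$. Starting from $v_0=0$, define

$$u_t=r+(\gamma-\beta)\mathcal B(v_t),\qquad v_{t+1}=\tau\lfloor V(u_t)/\tau+\theta_t\rfloor, \tag{7}$$

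with coordinatewise rounding. This sequence does not depend on the models. It satisfies

$$\|v_{t+1}-J^*\|\le(1-h/H)\|v_t-J^*\|+\zeta\|v_t\|+\tau.$$

Since $2H\zeta\le\tau$, induction gives $\|v_t-J^*\|\le H$, and hence $\|V(u_t)\|\le3H$. After $t_1=\lceil(H/h)\log(2H/\varepsilon)\rceil$ steps, the error is at most $\varepsilon/2+2\tau H/h\le\varepsilon$.

**Inner iteration.** To approximate $w^*=V(u_t)$, set $w_0=0$. For $0\le i<R$, let $w_{i+1}$ be the solution of

$$w=\operatorname{Max}\big(u_t+\beta\mathcal B(w_i)+\beta\widehat P_i(w-w_i)\big).$$

After one backup, this is an explicit decision process. The vector $w^*$ solves the same equation with the additional reward

$$\beta\big[(P-\widehat P_i)(w^*-w_i)+Pw_i-\mathcal B(w_i)\big].$$

Consequently,

$$\|w_{i+1}-w^*\|\le h\|(P-\widehat P_i)(w^*-w_i)\|+h\zeta\|w_i\|.$$

Along the sequence (7), the vector $w^*-w_i$ is independent of $\widehat P_i$. By Lemma 2(a), the first term is at most $\frac12\|w_i-w^*\|$ for all $i$ and $t$, except with probability $2mt_1Re^{-c\Lambda/8}\le\delta/3$. On that event, induction gives $\|w_i\|\le6H$ and

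$$\|w_R-w^*\|\le\eta:=3H2^{-R}+12H^2\zeta.$$

**Putting the steps together.** The algorithm runs (7) with $w_R$ in place of $V(u_t)$. Except with probability $2nt_1\eta/\tau\le\delta/3$, no coordinate of any $V(u_t)/\tau+\theta_t$ lies within $\eta/\tau$ of an integer. By induction on $t$, the algorithm then reproduces (7) exactly. These iterations use $t_1(R+1)=O(H^{2/3}\Lambda^2)$ backups.

To obtain a policy, replace $\varepsilon$ by $\varepsilon/(4H)$ and act greedily with respect to $r+\gamma\mathcal B(\widehat J)$. This vector is within $\varepsilon/(2H)$ of $r+\gamma PJ^*$. The chosen action loses at most $\varepsilon/H$ at each step, so the policy is $\varepsilon$-optimal. ∎

### 4.3 Proofs of Corollaries 1 and 2

The agents first use Lemma 5 to agree on a vector within $\zeta$ of $\bar r$, and clip it to $[0,1]$. This changes the value of every policy by at most $H\zeta$.

Each agent then runs the algorithm of Theorem 1 or Theorem 2, with accuracy $\varepsilon/2$ and the common seed. To answer a query $f$, the agents apply Lemma 5 to the vectors $P_if$, whose norms are at most $\|f\|$. All agents receive the same answer, so their computations remain identical. The answer is a deterministic function of $f$ satisfying (1) for $\bar P$, and it costs $O(\sqrt{\kappa(L)}(\Lambda+\log N))$ rounds. With a server it costs one round. This proves (a).

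For (b), condition on the samples and apply (a) to the empirical models. Their average is the empirical model of the pooled data, so Lemma 6 and the triangle inequality give (4). ∎

## 5 Technical Lemmas

**Lemma 1.** *For every probability vector $q$, the state decoded from a sketch has a distribution within total variation distance $\alpha/4$ of $q$.*

*Proof.* In one trial, put $z_i=q(y_i)\omega_i$ and $Z=\sum_iz_i$. Then $q\cdot f_0=Z$ and $q\cdot f_l=\sum_i\xi_{il}z_i$. At a state $y$ with $q(y)>0$, the values $z_i$ form a Poisson process on $[q(y),\infty)$ with intensity $q(y)z^{-2}dz$.

Call a point *large* if $z_i\ge1$. The large points are independent of the others, and their intensity is the product of $q$ and $z^{-2}dz$ on $[1,\infty)$. Let $\mathcal F$ be generated by $\theta$ and by the values $z_i$ and signs in all trials. Given $\mathcal F$, the state of each large point has distribution $q$. Acceptance in (3) is determined by $\mathcal F$.

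*Some trial is accepted.* The values of the points that are not large have expected sum

$$\sum_yq(y)\log(1/q(y))\le\ell.$$

With probability at least $\frac12\cdot e^{-1}\cdot\frac1{100\ell}\ge\frac1{600\ell}$, this sum is at most $2\ell$, there is exactly one large point, and its value is at least $100\ell$. In that case $Z\ge100$ and $|q\cdot f_l|\ge0.96Z$ for every $l$. Rounding changes each number by less than one, so (3) holds. The probability that no trial is accepted is therefore at most $e^{-U/(600\ell)}\le\alpha/8$.

*Accepted trials have a dominant point.* Acceptance implies $Z>29$ and $|q\cdot f_l|\ge0.9Z-1.9\ge0.8Z$ for every $l$. Condition on values with $\max_iz_i<0.6Z$. By Chebyshev's inequality over the signs, each of these $W$ independent events has probability at most

$$\frac{\sum_iz_i^2}{0.64Z^2}\le\frac{15}{16}.$$

Except with probability $U(15/16)^W\le\alpha/8$, every accepted trial therefore contains a point with $z_i\ge0.6Z$.

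Such a point is large. Moreover, $b_l(y_i)(q\cdot f'_l)\ge0.2Z>5$ for every $l$, so the decoder recovers $y_i$. Hence, on an $\mathcal F$-measurable event of probability at least $1-\alpha/4$, the output has conditional distribution $q$. ∎

Call an ideal model of $Q$ *$\eta$-stable* if it is unchanged whenever each product $Qf$ is replaced by a vector within $\eta\|f\|$ of it.

**Lemma 2.** *Let $\widehat Q$ be an ideal model of an $m\times n$ stochastic matrix $Q$.*

*(a) For each fixed $x$, we have $\Pr(\|(\widehat Q-Q)x\|>\alpha\|x\|)\le2m\,e^{-K\alpha^2/8}$.*

*(b) The model is $\eta$-stable except with probability $3mnKF\sqrt\eta$.*

*Proof.* (a) The $K$ samples in any one row are independent. By Lemma 1, the bias of their average on $x$ is at most $\alpha\|x\|/2$. Apply Hoeffding's inequality with deviation $\alpha\|x\|/2$, and take a union bound over rows. Independence between rows is not needed.

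(b) Each probe satisfies $\mathbb E\sqrt{\|f\|}\le\mathbb E\sum_i\sqrt{\omega_i}=2n$. Given $f$, the number $(Qf)(s)+\theta$ lies within $\eta\|f\|$ of an integer with probability at most

$$\min\{1,2\eta\|f\|\}\le\sqrt{2\eta\|f\|}.$$

The unconditional probability is at most $3n\sqrt\eta$. If this event occurs for none of the $mKF$ numbers, then no rounded value can change. ∎

**Lemma 3.** *Assume (5) and $p+2j\le3d+1$. If all uses of models in a call to $\mathrm{Apply}(j,p,f)$ are accurate, then its output is within $k^{-p}\|f\|$ of $Q_jf$.*

*Proof.* We use induction on $p+3j$, noting that $p+2j$ never increases in the recursion. If $j=0$, the claim follows from $\zeta\le H^{-4}\le k^{-3d-1}$. If $p=0$, it follows from $\|Q_jf\|\le\|f\|$.

Otherwise, write $Q=Q_{j-1}$ and $\widehat w=k^{-1}(I-\beta\widehat Q)^{-1}f$, and let $w^*$ be as in (6). Both $\|w\|$ and $\|w^*\|$ are at most $\|f\|$, and

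$$\widehat w-w^*=\beta(I-\beta\widehat Q)^{-1}(\widehat Q-Q)w^*.$$

Accuracy gives $\|\widehat w-w^*\|\le(k-1)\alpha\|f\|$. Truncating the series adds at most $\beta^{t_0}\|f\|\le\alpha\|f\|$. Thus $\|w-w^*\|\le k\alpha\|f\|$.

Let $\Delta=y-Qw$. By induction, $\|\Delta\|\le k^{-p-2}\|f\|$. The residual is

$$g=f-k(I-\beta Q)w+(k-1)\Delta=k(I-\beta Q)(w^*-w)+(k-1)\Delta.$$

Since $p\ge1$ and $k\ge4$,

$$\|g\|\le(2k^2\alpha+k^{-2})\|f\|\le\frac3{4k}\|f\|.$$

By induction, the call $\mathrm{Apply}(j,p-1,g)$ has error at most $\frac34k^{-p}\|f\|$.

Finally, the first identity in (2) gives

$$y+Q_jg-Q_jf=\Delta+(k-1)Q_j\Delta.$$

This has norm at most $k^{-p-1}\|f\|\le\frac14k^{-p}\|f\|$. Adding the two errors proves the claim. ∎

**Lemma 4.** *Assume (5). If all uses of models in $\mathrm{Solve}(j,f)$ are accurate, then its output $x$ satisfies*

$$\|x-(I-\gamma_jP)^{-1}f\|\le2^{1-R}k^j\|f\|,\qquad\|k^{-j}\mathcal B(x)-Q_jf\|\le2^{2-R}\|f\|.$$

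*Proof.* Write $G=(I-\gamma_jP)^{-1}$ and $h=k^j$, and let $e=Gf-x$ be the current error. The computed residual is $\rho=G^{-1}e+\nu$, where $\|\nu\|\le\zeta\|x\|$.

By (2) and Lemma 3, the increment of $x$ is within $\|\rho\|/k\le\|\rho\|/4$ of $G\rho=e+G\nu$. The next error therefore satisfies

$$\|e'\|\le h\|\nu\|+\tfrac14(2\|e\|+\|\nu\|)\le\tfrac12\|e\|+2h\zeta\|x\|.$$

Initially $\|e\|\le h\|f\|$. While this holds, $\|x\|\le2h\|f\|$, and (5) bounds the last term by $2^{-R-1}h\|f\|$. So the bound on $\|e\|$ persists, and after $R$ steps $\|e\|\le2^{1-R}h\|f\|$.

Since $Q_jf=h^{-1}PGf$, the second error in the lemma is at most $(2^{1-R}+2\zeta)\|f\|\le2^{2-R}\|f\|$. ∎

**Lemma 5.** *Suppose that agent $i$ holds $x_i\in\mathbb R^m$. In $O(\sqrt{\kappa(L)}\log(2N/\zeta))$ rounds, with messages of $m$ numbers, the agents can deterministically compute one common vector within $\zeta\max_i\|x_i\|$ of the average.*

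*Proof.* As in Chebyshev acceleration [3], there is a polynomial $\phi$ of degree $t=O(\sqrt{\kappa(L)}\log(2N/\zeta))$ with $\phi(0)=1$ and $|\phi|\le\zeta/(2N)$ on the nonzero spectrum of $L$. In spectral norm,

$$\|\phi(L)-N^{-1}\mathbf1\mathbf1^\top\|_2\le\zeta/(2N).$$

Applying $\phi(L)$ takes $t$ rounds and gives every agent the required accuracy.

All entries of $\phi(L)$ are positive, so the graph has diameter at most $t$. After $t$ further rounds of taking coordinatewise maxima with their neighbors, all agents hold the same vector. Taking maxima preserves the accuracy. ∎

The last lemma adapts the total variance argument of [21] to samples that need not be identically distributed.

**Lemma 6.** *In the sampling model, let $\widetilde J$ be the optimal value of the pooled empirical model $(\widehat P,\widehat r)$, and put $\iota=\log(4m/\delta)$. With probability at least $1-\delta$,*

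$$\|\widetilde J-J^*\|\le17\sqrt{H^3\iota/(NT)}.$$

*Proof.* Both values lie in $[0,H]$, so we may assume $NT\ge64H\iota$. Set

$$\lambda=\sqrt{\iota/(HNT)}\le\frac1{8H},\qquad e=(\widehat P-\bar P)J^*.$$

Let $\sigma^2\in\mathbb R^m$ contain the variances of $J^*$ under the rows of $\widehat P$.

Fix a row. Let $X_1,\dots,X_{NT}$ be the sampled values of $J^*$, minus the entry of $\bar PJ^*$ for that row. These variables are independent and bounded by $H$ in absolute value, and their means sum to zero. The inequality $\exp(x-x^2)\le1+x$, valid for $|x|\le1/2$, gives

$$\mathbb E\exp\Big(\pm\lambda\sum_lX_l-\lambda^2\sum_lX_l^2\Big)\le1.$$

With probability at least $1-\delta/2$, every row therefore satisfies $|e|\le\lambda(\sigma^2+e^2)+\iota/(\lambda NT)$. Since $\lambda|e|\le1/2$, this implies

$$|e|\le2\lambda\sigma^2+2\iota/(\lambda NT). \tag{8}$$

Fix any deterministic policy, and restrict all quantities to its rows. Put $G=(I-\gamma\widehat P)^{-1}$, $X=\|G|e|\|$ and $Y=H-J^*$. Since $J^*\ge\gamma\bar PJ^*$, we have $Y\le\widehat PY+1+|e|$. Also $0\le Y\le H$, so

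$$\sigma^2=\widehat P(Y^2)-(\widehat PY)^2\le-(I-\gamma\widehat P)(Y^2)+3H+2H|e|.$$

Hence $G\sigma^2\le3H^2+2HX$. Applying $G$ to (8) gives

$$X\le6\lambda H^2+4\lambda HX+2H\iota/(\lambda NT),$$

and therefore $X\le16\sqrt{H^3\iota/(NT)}$. This holds for all policies simultaneously.

Now $J^*$ is the optimal value of the model with transitions $\widehat P$ and rewards $\bar r-\gamma e$. Thus $\|\widetilde J-J^*\|$ is at most the largest $X$ over policies, plus $H\|\widehat r-\bar r\|$. By Hoeffding's inequality, the latter term is at most $H\sqrt{\iota/(2NT)}$ with probability at least $1-\delta/2$. ∎

## 6 Discussion

A Markov reward process can be evaluated with a number of backups that is subpolynomial in the horizon. Distributed averaging therefore suffices to evaluate a policy from private, heterogeneous data at nearly the cost of a single consensus problem.

The result has clear limits. The constants in Theorem 1 are large, so it is an asymptotic statement, and we do not claim a practical gain at ordinary horizons. The agents must retain their empirical models while the protocol runs. The analysis is tabular, and Remark 2 suggests an obstacle to extending it to general linear features.

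Two questions remain open. The first is whether $2^{O(\sqrt{\log H})}$ can be replaced by a power of $\log H$. The second is whether policy optimization also needs only $H^{o(1)}$ backups. Our recursion does not establish this, because the long-range transition matrices change with the policy and their models can no longer be reused.
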